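\documentclass[11pt]{amsart}

\usepackage{amssymb,amsfonts,amsmath}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{theorem}[thm]{Theorem}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{corollary}[thm]{Corollary}
\newtheorem{proposition}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[thm]{Remark}

\newcommand{\sM}{{\mathcal M}}
\newcommand{\sC}{{\mathcal C}}
\newcommand{\QQ}{{\mathbb Q}}
\newcommand{\CC}{{\mathbb C}}
\newcommand{\EE}{{\mathbb E}}
\newcommand{\PP}{{\mathbb P}}

\begin{document}

\title[Barth-type theorems for moduli spaces of curves]{Barth-type theorems for subvarieties of moduli spaces of curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that closed subvarieties of small codimension in $\sM_g$,
however special or singular, inherit several basic properties of
$\sM_g$. Franchetta's conjecture holds, up to torsion, over every
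closed subvariety of codimension at most $(g-4)/9$. Normal
subvarieties of codimension at most $(g-4)/6$ have first Betti number
zero, and smooth ones have no holomorphic forms of small positive
degree. The proofs combine the Madsen-Weiss theorem with a strict
positivity property of the $\lambda_g\lambda_{g-1}$ pairing.
\end{abstract}
\maketitle

\section{Introduction}

Let $\sM_g\subset\overline{\sM}_g$ be the moduli stacks of smooth and
of stable complex curves of genus $g\geq3$. Let
$\pi:\sC_g\rightarrow\sM_g$ be the universal curve and
$\EE=\pi_*\omega_\pi$ the Hodge bundle. We use the tautological classes
$$\psi=c_1(\omega_\pi),\qquad \kappa_i=\pi_*(\psi^{i+1}),\qquad
\lambda_i=c_i(\EE)$$
and their usual extensions over $\overline{\sM}_g$. Cohomology has
rational coefficients unless others are indicated, so it is the same
for a stack and for its coarse space. A \emph{subvariety} is an
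integral closed substack. It may have arbitrary singularities, and
nothing is assumed about its behavior at the boundary.

Since $\lambda_g\lambda_{g-1}$ vanishes on the boundary, the integral
$$\int_{\overline{\sM}_g}u\,\lambda_g\lambda_{g-1},\qquad u\in H^{2g-4}(\overline{\sM}_g),$$
depends only on the restriction of $u$ to $\sM_g$. Liu and Xu
\cite{LX} found recursions for the $\lambda_g\lambda_{g-1}$ integrals
of $\kappa$ and $\psi$ classes, parallel to their recursions for
higher Weil-Petersson volumes. Their motivation was Faber's conjecture
\cite{Fa} that this pairing makes the tautological ring of $\sM_g$
resemble the cohomology of a projective manifold of dimension $g-2$.
Pixton \cite{Pi} has recently shown that the conjectured duality fails
for $g=25$. Here we use the pairing to compare $\sM_g$ with a
projective variety in another way, through its subvarieties.

Small codimension is a severe restriction in projective space. By
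Barth's theorem \cite{Ba}, a smooth subvariety of small codimension
has the cohomology of the ambient space in low degrees. Fulton and
Hansen \cite{FH} obtained related results for singular subvarieties.
Their proofs use the homogeneity of projective space, and the negatively
curved space $\sM_g$ has no such property. We show that it
nevertheless satisfies theorems of the same kind, in a range of
codimensions linear in $g$.

For a subvariety $j:Z\hookrightarrow\sM_g$ of codimension $c$, define
$$\rho:H^k(Z)\longrightarrow H^{k+2c}(\sM_g)$$
by letting $\rho(\alpha)$ be the Poincar\'e dual of
$j_*(\alpha\cap[Z])$. We write $[Z]$ also for $\rho(1)$.

\begin{theorem}
Let $Z\subset\sM_g$ be a subvariety of codimension $c\geq1$, and suppose that
$$12c+3(c+1)k\leq 2g-2.$$
Then for every $\alpha\in H^k(Z)$ there is a unique polynomial
$r(\alpha)\in\QQ[\kappa_1,\kappa_2,\dots]$ of cohomological degree $k$ such that
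$$\rho(\alpha)=r(\alpha)\cdot[Z].$$
The restriction $H^k(\sM_g)\rightarrow H^k(Z)$ is injective, and
$H^k(Z)=H^k(\sM_g)\oplus\ker\rho$.
\end{theorem}

In the next two theorems we show that certain geometric objects on $Z$
cannot lie in the second summand.

\begin{theorem}
Let $Z\subset\sM_g$ be a subvariety of codimension $c\geq1$. Suppose
that $k\geq1$ and $6c+3k\leq g-1$.
\begin{enumerate}
\item[i)] Under any morphism from $Z$ to a smooth projective variety,
every holomorphic $k$-form pulls back to zero on the smooth locus of
$Z$. In particular, every morphism from $Z$ to an abelian variety is
constant.
\item[ii)] If $Z$ is smooth, a smooth projective variety birational to
its coarse space has no nonzero holomorphic $k$-form.
\item[iii)] If $Z$ is normal, then $H^1(Z)=0$.
\end{enumerate}
\end{theorem}

Franchetta's conjecture asserts that the only line bundles on the
generic curve are the powers of the canonical bundle. It follows from
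Harer's computation of $H^2(\sM_g)$; see \cite{Har1,AC,Me}. Up to
torsion, it remains true over every subvariety of small codimension.

\begin{theorem}
Let $Z\subset\sM_g$ be a subvariety of codimension $c$, where
$1\leq c\leq(g-4)/9$. Let $L$ be a line bundle of relative degree $d$
on $\pi^{-1}(Z)$. Then there is an integer $m\geq1$ such that
$$L^{m(2g-2)}|_C\cong K_C^{md}$$
for every fiber $C$ over $Z$.
\end{theorem}

The proof also gives the following double point theorem. It applies,
for example, to each irreducible component of a universal
Brill-Noether locus whose image has small codimension.

\begin{corollary}
Let $Y$ be a subvariety of the universal Picard variety
$\mathrm{Pic}^d\rightarrow\sM_g$ whose image has codimension $c$,
where $1\leq c\leq(g-4)/9$. Then either $L^{2g-2}\otimes K_C^{-d}$ is
torsion for all $(C,L)\in Y$, or $Y$ contains two different line
bundles on the same smooth curve.
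\end{corollary}

These results fall short of a complete analogue of Barth's theorem.
For smooth $Z$ such an analogue would say that $\ker\rho=0$ in all low
degrees. We prove this only in degree one and for the classes of the
holomorphic forms in Theorem 1.2. In particular we do not prove that
such a $Z$ has Picard number one. We also do not claim that the
constants are optimal.

The proofs have two ingredients. The first is the identity
$\rho(\alpha)\rho(\beta)=[Z]\rho(\alpha\beta)$. This is a form of the
self-intersection formula used in Hartshorne's proof \cite{Ha} of
Barth's theorem. Where Hartshorne applies hard Lefschetz, we apply
unique factorization in the stable cohomology of $\sM_g$. The second
is that $\lambda_g\lambda_{g-1}$ detects positive forms of small degree
on $Z$. The pointwise positivity of the Chern forms of $\EE$ was used
by Keel and Sadun \cite{KS} to study compact subvarieties of
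$\mathcal A_g$, and we borrow this point of view from them. The
strictness that we need comes from the base-point-free pencil trick.

Section 2 contains the positivity statement. Theorems 1.1 and 1.2 are
proved in Section 3, and Theorem 1.3 and its corollary in Section 4.

\vskip 30pt
\section{Positivity of the $\lambda_g\lambda_{g-1}$ pairing}

We begin with a standard regularization argument.

\begin{lemma}
Let $Y$ be a smooth projective variety, $D\subset Y$ a divisor, and
$L_1,\dots,L_n$ nef line bundles. Suppose that each $L_i$ has a smooth
metric on $Y\setminus D$ which is bounded below by a smooth metric on
$Y$ and has Chern form $\omega_i\geq0$. Let $T$ be a closed positive
current of bidimension $(n,n)$ on $Y$, smooth on $Y\setminus D$. Then
$$\int_Y[T]\,c_1(L_1)\cdots c_1(L_n)\geq\int_{Y\setminus D}T\wedge\omega_1\wedge\cdots\wedge\omega_n.$$
\end{lemma}
\begin{proof}
Write $\omega_i=\theta_i+dd^cu_i$, where $\theta_i$ is a smooth Chern
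form on $Y$ and $u_i$ is bounded above. Let $s$ be an equation of $D$,
measured in a smooth metric. Choose a K\"ahler form $\omega$ with
$\omega+dd^c\log\|s\|^2\geq0$ on $Y\setminus D$. Fix $\epsilon>0$ and
a compact set $K\subset Y\setminus D$.

Since $L_i$ is nef, there is a smooth function $v_i$ with
$\theta_i+\epsilon\omega+dd^cv_i>0$. Let $w_i$ be a regularized
maximum \cite[I.5.18]{Dem} of
$$u_i+\epsilon\log\|s\|^2\qquad\text{and}\qquad v_i-M.$$
It equals the second function near $D$. For large $M$ it equals the
first near $K$. Hence $\omega_i'=\theta_i+\epsilon\omega+dd^cw_i$ is
smooth and semipositive on $Y$, and $\omega_i'\geq\omega_i$ on $K$. So
$$\int_Y[T]\prod_i\big(c_1(L_i)+\epsilon[\omega]\big)
=\int_YT\wedge\bigwedge_i\omega'_i\geq\int_KT\wedge\bigwedge_i\omega_i.$$
Let $\epsilon\rightarrow0$, and then let $K$ exhaust $Y\setminus D$.
\end{proof}

A \emph{model} of a subvariety $Z\subset\sM_g$ is a morphism
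$f:X\rightarrow\overline{\sM}_g$ from a smooth projective variety,
generically finite onto the closure of $Z$, such that
$X^\circ=f^{-1}(\sM_g)$ is the complement of a simple normal crossing
divisor. Models exist by resolution of singularities, because
$\overline{\sM}_g$ has a finite cover by a projective variety. We keep
the names of bundles and classes after pulling them back to $X$.

Call a closed positive $(k,k)$-current on $X$ \emph{admissible} if, on
some dense Zariski open set, it is a smooth form which is not
identically zero and which at each point is a sum of forms
$i^{k^2}\alpha\wedge\overline\alpha$, with $\alpha$ of type $(k,0)$.
For $k=1$ the last condition just says that the form is semipositive.

\begin{proposition}
Let $Z\subset\sM_g$ be a subvariety of codimension $c\leq g-3$, with a
model $f:X\rightarrow\overline{\sM}_g$. Let $T$ be an admissible
$(k,k)$-current on $X$, and suppose that $m=g-2-c-k\geq0$. Then
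\begin{equation}\label{pos}
\int_X[T]\,\kappa_1^{m}\lambda_g\lambda_{g-1}>0.
\end{equation}
In particular, the restriction of $f_*[T]$ to $\sM_g$ is nonzero.
\end{proposition}
\begin{proof}
The kernel of $H^*(\overline{\sM}_g)\rightarrow H^*(\sM_g)$ is spanned
by push-forwards under the gluing maps of the boundary divisors
\cite[8.2.8]{De}. The class $\lambda_g\lambda_{g-1}$ pulls back to zero
under each of these maps \cite{Fa}. So the last assertion follows from
\eqref{pos}. For the same reason, the relation
$\kappa_1=12\lambda_1-\delta$ allows us to replace $\kappa_1$ by
$\lambda_1$ when proving \eqref{pos}.

\smallskip
\emph{Step 1: reduction to one point of $X$.}
Let $p:\PP\rightarrow X$ be the bundle of rank one quotients of $\EE$,
and put $\eta=c_1(\mathcal O(1))$. Mumford's relation
$c(\EE)c(\EE^\vee)=1$ \cite{Mu} gives $p_*\eta^{g-1+l}=\lambda_l$. So
on $Y=\PP\times_X\PP$ we have
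\begin{equation}\label{up}
\int_X[T]\lambda_1^m\lambda_g\lambda_{g-1}
=\int_Y[T]\,\lambda_1^m\,\eta_1^{2g-1}\eta_2^{2g-2}.
\end{equation}

The bundle $\EE$ is nef on $X$ \cite[Theorem 5]{Ka}. Its Hodge metric
is bounded below by a smooth metric. Indeed, near any point of $X$ we
may integrate only over a fixed family of small discs, one in each
component of the special fiber. This gives a continuous positive
definite Hermitian form that is smaller than the Hodge metric. The
induced metrics on $\det\EE$ and $\mathcal O(1)$ are therefore also
bounded below.

Let $x\in X^\circ$ correspond to the curve $C$, and put
$Q=H^0(C,2K_C)$. The codifferential of $f$ lets us regard elements of
$Q$ as covectors at $x$. Let $e_1,\dots,e_g$ be an orthonormal basis of
$H^0(K_C)$. By Griffiths' formula \cite{Gr}, the curvature of $\EE$
evaluated on a unit vector $v$ is the semipositive $(1,1)$-form
$$\gamma_v=a\,i\sum_{l=1}^g(ve_l)\wedge\overline{(ve_l)},$$
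where $a>0$ is a universal constant and $ve_l\in Q$ is the product of
differentials. The Chern form of $\det\EE$ is
$\gamma=\sum_l\gamma_{e_l}$. At the point of $\PP$ given by the
quotient $\EE_x/v^\perp$, split the tangent space using the Chern
connection. The Chern form of $\mathcal O(1)$ is then the sum of
$\gamma_v$ and the Fubini-Study form of the fiber.

Thus Lemma 2.1 applies to \eqref{up}. At the point of $Y$ given by
$(x,v,w)$, the resulting integrand is a positive multiple of the
product of the two Fubini-Study volume forms with
\begin{equation}\label{point}
T_x\wedge\gamma^m\wedge\gamma_v^{\,g}\wedge\gamma_w^{\,g-1}.
\end{equation}
The integrand is continuous and nonnegative. So it suffices to find one
triple $(x,v,w)$ for which \eqref{point} is positive.

\smallskip
\emph{Step 2: the choice of $x$, $v$ and $w$.}
The hyperelliptic locus has codimension $g-2>c$. We may therefore choose
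$x$, in the open set from the definition of admissibility, so that $C$
is smooth and not hyperelliptic, $df$ is injective at $x$, and
$T_x\neq0$. Then $T_x^*X=Q/N$ with $\dim N=c$. By Noether's theorem the
products $e_le_{l'}$ span $Q$, so $\gamma$ is positive definite.

Let $i^{k^2}\alpha\wedge\overline\alpha$ be a nonzero summand of $T_x$.
Lift $\alpha$ to $\widetilde\alpha\in\bigwedge^kQ$, and let $\nu$
generate $\bigwedge^cN$. Then $\nu\wedge\widetilde\alpha$ is a nonzero
element of
$$\textstyle\bigwedge^{c+k}Q\subset H^0\big(C^{c+k},(2K_C)^{\boxtimes(c+k)}\big).$$
Since $c+k\leq g-2$, a general divisor $P=p_1+\cdots+p_{g-2}$ has the
following two properties.
\begin{enumerate}
\item[a)] The section $\nu\wedge\widetilde\alpha$ does not vanish at
$(p_1,\dots,p_{c+k})$.
\item[b)] We have $h^0(P)=1$, and $|K_C-P|$ is a pencil without base points.
\end{enumerate}
For b), note that a base point $q$ would satisfy $h^0(P+q)\geq2$. On a
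nonhyperelliptic curve, the effective divisors of degree $g-1$ that move
form a family of dimension at most $g-3$ \cite[Chapter IV]{ACGH}.

Let $v,w$ be an orthonormal basis of $H^0(K_C-P)$. By the
base-point-free pencil trick, the kernel of
$$H^0(K_C-P)\otimes H^0(K_C)\longrightarrow H^0(2K_C-P)$$
is isomorphic to $H^0(P)$ and has dimension one. Since
$h^0(2K_C-P)=2g-1$, we get
$$vH^0(K_C)+wH^0(K_C)=H^0(2K_C-P).$$
The form $\gamma_v^g\wedge\gamma_w^{g-1}$ is a positive multiple of
$\sum_li^{(2g-1)^2}\xi_l\wedge\overline{\xi_l}$, where
$$\xi_l=ve_1\wedge\cdots\wedge ve_g\wedge\bigwedge_{l'\neq l}we_{l'}.$$
By the preceding equality, at least one of the $\xi_l$, say $\xi$,
generates $\bigwedge^{2g-1}H^0(2K_C-P)$.

By a), the element $\nu\wedge\widetilde\alpha$ has nonzero image in the
exterior algebra of $Q/H^0(2K_C-P)$. This means that
$\xi\wedge\nu\wedge\widetilde\alpha\neq0$ in $\bigwedge Q$.
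Equivalently, $\zeta=\xi\wedge\alpha$ is nonzero in $\bigwedge(Q/N)$. It
has degree $n=2g-1+k$, and $n+m=\dim X$. As $\gamma$ is positive
definite, we have $i^{n^2}\zeta\wedge\overline\zeta\wedge\gamma^m>0$.
All the other terms of \eqref{point} are nonnegative, so \eqref{point}
is positive.
\end{proof}

Taking $k=0$ and $T=1$, we see that
\begin{equation}\label{nonzero}
[Z]\neq0\quad\text{in }H^{2c}(\sM_g),\qquad c\leq g-3.
\end{equation}

\vskip 30pt
\section{Proofs of Theorems 1.1 and 1.2}

Put $n_g=\lfloor(2g-2)/3\rfloor$. We use the Madsen-Weiss theorem
\cite{MW} together with Harer's stability theorem \cite{Har2}, in the
range due to Boldsen \cite{Bo} and Randal-Williams \cite{RW}.

\begin{lemma}
The homomorphisms
$$\QQ[\kappa_1,\kappa_2,\dots]\rightarrow H^*(\sM_g),\qquad
\QQ[\psi,\kappa_1,\kappa_2,\dots]\rightarrow H^*(\sC_g)$$
are bijective in cohomological degrees at most $n_g$.
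\end{lemma}
\begin{proof}
The cited theorems give the first statement. They give the same
statement for the mapping class group of a surface with one boundary
component. This group is the fundamental group of the circle bundle of
$\omega_\pi$ over $\sC_g$, which is aspherical. Its cohomology thus
comes from $\sC_g$ in degrees at most $n_g$. In this range the Gysin
sequence splits into short exact sequences, and the second statement
follows by induction on the degree.
\end{proof}

The map $\rho$ of the introduction is defined for any subvariety $Z$ of
$U=\sM_g$ or $U=\sC_g$, because the coarse space of $U$ is a rational
homology manifold. No smoothness of $Z$ is needed in the next lemma.

\begin{lemma}
For all $\alpha,\beta\in H^*(Z)$,
$$\rho(\alpha)\rho(\beta)=[Z]\cdot\rho(\alpha\beta).$$
\end{lemma}
\begin{proof}
We work on coarse spaces. Choose an open neighborhood $\Omega$ of $Z$
that deformation retracts onto $Z$, and regard $\alpha$ and $\beta$ as
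classes on $\Omega$. Let
$$\tau\in H^{2c}(\Omega,\Omega\setminus Z)=H^{2c}(U,U\setminus Z)$$
be the fundamental class of $Z$. Then $\rho(\alpha)$ is the image of
$\alpha\tau$ under the multiplicative map
$H^*(U,U\setminus Z)\rightarrow H^*(U)$. Since $\tau$ has even degree,
$(\alpha\tau)(\beta\tau)=\tau\cdot(\alpha\beta\tau)$.
\end{proof}

\begin{lemma}
Let $Z\subset U$ have codimension $c$, and assume that $[Z]\neq0$. Let
$\alpha\in H^k(Z)$.
\begin{enumerate}
\item[i)] If $4c+(c+1)k\leq n_g$, then $\rho(\alpha)=r\cdot[Z]$ for a
unique $r\in H^k(U)$.
\item[ii)] If $\rho(\alpha)=0$, $\beta\in H^l(Z)$ and $4c+k+l\leq n_g$,
then $\rho(\alpha\beta)=0$. This also holds with complex coefficients.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $R$ be the polynomial ring attached to $U$ in Lemma 3.1. Since $R$
and $R\otimes\CC$ are domains, ii) follows from Lemma 3.2, and the
class $r$ in i) is unique.

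For existence, regard $x_l=\rho(\alpha^l)$, for $0\leq l\leq c+1$, as
elements of $R$. In particular $x_0=[Z]$. By Lemma 3.2,
$$x_1x_l=x_0x_{l+1},\qquad 0\leq l\leq c.$$
These identities have degree at most $4c+(c+1)k$, so they hold in $R$.
They imply the following identity in $R$:
$$x_1^{c+1}=x_0^c\,x_{c+1}.$$

We may assume that $x_1\neq0$. Let $q$ be an irreducible factor of
$x_0$, with multiplicity $e$ in $x_0$ and $e'$ in $x_1$. Since $x_0$ has
degree $2c$ and $q$ has degree at least $2$, we have $e\leq c$.
Therefore
$$e'\geq\frac{ce}{c+1}=e-\frac{e}{c+1}>e-1.$$
So $e'\geq e$ for every $q$, and $x_0$ divides $x_1$.
\end{proof}

\bigskip
\noindent{\bf Proof of Theorem 1.1} \smallskip

The hypothesis says that $4c+(c+1)k\leq n_g$, and it implies
$c\leq g-3$. By \eqref{nonzero} and Lemma 3.3, the polynomial
$r(\alpha)$ exists and is unique. The projection formula gives
$r(j^*u)=u$ for $u\in H^k(\sM_g)$. So $r$ is a left inverse of $j^*$,
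and its kernel is $\ker\rho$. \qed

\bigskip
We deduce Theorem 1.2 from the following statement.

\begin{proposition}
Let $Z\subset\sM_g$ be a subvariety of codimension $c\geq1$, with a
model $f:X\rightarrow\overline{\sM}_g$. Suppose that $k\geq1$ and
$6c+3k\leq g-1$. Let $\phi$ be a holomorphic $k$-form on $X$ whose class
on $X^\circ$ is the pull-back of some $\alpha\in H^k(Z,\CC)$. Then
$\phi=0$.
\end{proposition}
\begin{proof}
The map $X^\circ\rightarrow Z$ is proper and generically finite, of some
degree $e>0$. Hence
\begin{equation}\label{push}
f_*f^*\beta=e\,\rho(\beta)\quad\text{in }H^*(\sM_g,\CC),\qquad\beta\in H^*(Z,\CC).
\end{equation}
The class $f_*[\phi]$ on $\overline{\sM}_g$ has Hodge type $(k+c,c)$.
Restriction to $\sM_g$ is a morphism of mixed Hodge structures, and by
Lemma 3.1 the group $H^{k+2c}(\sM_g)$ is spanned by algebraic classes.
Since $k\geq1$, the restriction of $f_*[\phi]$ is zero. So
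$\rho(\alpha)=0$ by \eqref{push}.

As $4c+2k\leq n_g$, Lemma 3.3 ii) gives $\rho(\alpha\overline\alpha)=0$.
By \eqref{push} again, the class
$f_*[i^{k^2}\phi\wedge\overline\phi]$ vanishes on $\sM_g$. If
$\phi\neq0$, the form $i^{k^2}\phi\wedge\overline\phi$ is admissible,
and this contradicts Proposition 2.2.
\end{proof}

\bigskip
\noindent{\bf Proof of Theorem 1.2} \smallskip

Recall that a holomorphic form on a smooth projective variety is closed,
and that it stays holomorphic when pulled back by a rational map from a
smooth variety.

In i), the given form therefore defines a class on $Z$ and a compatible
holomorphic form on $X$. In ii), a form on the birational variety pulls
back to compatible closed holomorphic forms on the smooth stack $Z$ and
on $X$. In both cases Proposition 3.4 shows that the form on $X$
vanishes. The statement about abelian varieties is the case $k=1$ of i).

Now let $Z$ be normal. The image of $\pi_1(X^\circ)$ has finite index in
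the fundamental group of the coarse space of $Z$. So $H^1(Z)$ is a mixed
Hodge substructure of $H^1(X^\circ)$. Its intersection with
$W_1H^1(X^\circ)=H^1(X)$ is a Hodge structure of weight one. By
Proposition 3.4 this intersection contains no nonzero holomorphic
$1$-form, so it is zero. Thus $H^1(Z)$ is pure of type $(1,1)$.

Suppose that $H^1(Z)\neq0$. Then there is a nonzero logarithmic $1$-form
on $X^\circ$ with periods in $2\pi i\mathbb Z$. It equals $d\log u$ for
a nonconstant morphism $u:X^\circ\rightarrow\CC^*$. After blowing up in
the boundary, we may extend $u$ to a morphism $X\rightarrow\PP^1$. The
pull-back $T$ of the Fubini-Study form is admissible. Its class vanishes
on $X^\circ$, so $f_*[T]$ vanishes on $\sM_g$. This contradicts
Proposition 2.2. \qed

\begin{remark}
By \eqref{nonzero} and Lemma 3.1, subvarieties whose codimensions add up
to at most $(g-1)/3$ have classes with nonzero product. They therefore
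have a common point in $\sM_g$, as they would in projective space.
\end{remark}

\vskip 30pt
\section{Line bundles on the universal curve}

Let $f:X\rightarrow\overline{\sM}_g$ be a model, and let
$J\rightarrow X^\circ$ be the family of Jacobians. Locally on the base,
$J$ is identified with a product with the real torus
$H_1(C,\mathbb R/\mathbb Z)$. The coordinates on this torus are called
Betti coordinates. The polarization defines a closed $2$-form $\beta_J$
on $J$ that is constant in these coordinates. We use the following
standard facts.
\begin{enumerate}
\item[(B1)] The form $\beta_J$ is semipositive of type $(1,1)$, and
$[n]^*\beta_J=n^2\beta_J$. For a section $\sigma$, the form
$\sigma^*\beta_J$ vanishes identically if and only if the Betti
coordinates of $\sigma$ are locally constant \cite{Mo,ACZ}.
\item[(B2)] The symmetric rigidified line bundle $\mathcal B$ obtained
from the Poincar\'e bundle, which induces twice the polarization, has a
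metric with Chern form $2\beta_J$. If $\sigma$ is given by a line bundle
$M$ of relative degree zero, then $\sigma^*\mathcal B$ is the inverse of
the Deligne pairing $\langle M,M\rangle$ \cite{MB}. Hence
$[\sigma^*\beta_J]=-\frac12\pi_*c_1(M)^2$.
\item[(B3)] (Manin's theorem of the kernel \cite{Ma,ACZ}.) If $J$ has no
constant factor, even after a finite \'etale base change, then an
algebraic section with locally constant Betti coordinates is torsion.
\end{enumerate}

The next lemma is also well known. We include a short proof.

\begin{lemma}
For an algebraic section $\sigma$ of $J$, the form $\sigma^*\beta_J$
extends to a closed positive current on $X$.
\end{lemma}
\begin{proof}
Over a dense Zariski open set $V\subset X^\circ$, sections of
$\mathcal B^2$ define a morphism $\varphi:J|_V\rightarrow\PP^r$. Then
$\varphi^*\omega_{FS}=4\beta_J+dd^cu$ for a smooth function $u$, and $u$
is bounded over compact subsets of $V$. Therefore
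$$n^{-2}(\varphi\circ n\sigma)^*\omega_{FS}\longrightarrow4\sigma^*\beta_J$$
as currents on $V$.

Fix a polarization of $X$. The mass of
$(\varphi\circ n\sigma)^*\omega_{FS}$ is the Weil height of $n\sigma$
over the function field $\CC(X)$. By the N\'eron-Tate theorem this
height is $O(n^2)$. So $\sigma^*\beta_J$ has finite mass. Its extension
by zero is closed by the Skoda-El Mir theorem \cite[III.2.3]{Dem}.
\end{proof}

\bigskip
\noindent{\bf Proof of Theorem 1.3} \smallskip

The subvariety $\sC_Z=\pi^{-1}(Z)$ of $\sC_g$ has codimension $c$. Its
class is $\pi^*[Z]$, which is nonzero by \eqref{nonzero} and Lemma 3.1.
In this proof, $\rho$ denotes the map associated with
$\sC_Z\subset\sC_g$.

The hypothesis $g\geq9c+4$ means that $4c+2(c+1)\leq n_g$. So Lemma 3.3
i) applies to $\ell=c_1(L)$. It gives $a,b\in\QQ$ such that
$$t=\ell-a\psi-b\kappa_1\in H^2(\sC_Z)$$
satisfies $\rho(t)=0$. Since $4c+4\leq6c+2\leq n_g$, Lemma 3.3 ii) gives
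$\rho(t^2)=0$.

Choose a model $f:X\rightarrow\overline{\sM}_g$ of $Z$, and pull $t$
back to the family of curves over $X^\circ$. Pushing the two equalities
forward to $\sM_g$, we find
\begin{equation}\label{two}
f_*\pi_*t=0,\qquad f_*\pi_*(t^2)=0\qquad\text{in }H^*(\sM_g).
\end{equation}
The first class is a positive multiple of $\big(d-a(2g-2)\big)[Z]$. So
$a=d/(2g-2)$, and $t$ has relative degree zero.

Put $M=L^{2g-2}\otimes\omega_\pi^{-d}$. Then
$c_1(M)=(2g-2)(t+b\kappa_1)$. Since $\kappa_1$ is pulled back from the
base and $\pi_*t=0$, we have
$$\pi_*c_1(M)^2=(2g-2)^2\pi_*(t^2).$$
Let $\sigma$ be the section of $J$ defined by $M$, and let $T$ be the
extension of $\sigma^*\beta_J$ given by Lemma 4.1. By (B2) and
\eqref{two}, the class $f_*[T]$ vanishes on $\sM_g$. By Proposition 2.2
the current $T$ is not admissible, so $\sigma^*\beta_J=0$. By (B1), the
Betti coordinates of $\sigma$ are locally constant.

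It remains to check the hypothesis of (B3). Suppose that $J$ had a
constant factor after a finite \'etale base change. At a general point of
$X$, this would give a nonzero $v\in H^0(K_C)$ killed by cup product
with the Kodaira-Spencer class of every tangent vector to $X$. Then
$vH^0(K_C)$ would lie in the conormal space of $Z$. These spaces have
dimensions $g$ and $c<g$, which is impossible.

So $m\sigma=0$ for some $m\geq1$. Since $X^\circ\rightarrow Z$ is
surjective, $M^m$ is trivial on every fiber over $Z$. \qed

\bigskip
\noindent{\bf Proof of Corollary 1.4} \smallskip

Let $Z$ be the image of $Y$. It is closed, because
$\mathrm{Pic}^d\rightarrow\sM_g$ is proper. Suppose that $Y$ contains
only one line bundle on each curve of $Z$. Then $Y\rightarrow Z$ is
finite and birational, and all its geometric fibers are single points.
The same holds for the map of universal curves
$\sC_Y\rightarrow\sC_Z$. So this map is a homeomorphism on coarse
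spaces, and $H^*(\sC_Y)=H^*(\sC_Z)$.

Pull back the Poincar\'e bundle on the fibered square of the universal
Jacobian by the map
$$(C,L,p)\longmapsto\big(L^{2g-2}\otimes K_C^{-d},\ \mathcal O_C((2g-2)p)\otimes K_C^{-1}\big).$$
We obtain a line bundle $L'$ on $\sC_Y$ whose restriction to the fiber
over $(C,L)$ is a fixed nonzero power of $L^{2g-2}\otimes K_C^{-d}$.

The class $c_1(L')$ descends to $\sC_Z$. For a model of $Z$, the map
$X^\circ\rightarrow Z$ factors through $Y$, because $X^\circ$ is normal.
The proof of Theorem 1.3 used only a class in $H^2(\sC_Z)$ whose
pull-back over $X^\circ$ is the Chern class of a line bundle. It
therefore applies to $L'$, which has relative degree zero, and shows
that $L'$ is torsion on every fiber. \qed

$$ \ \ \ \ $$

\end{document}
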